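\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\NS}{\mathrm{NS}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem}{Theorem}
\newtheorem*{fact}{Fact}

\begin{document}

\title[Demailly-Semple invariants of order 6]
{Failure of finite generation\\ for Demailly-Semple invariants\\
from jet order 6 on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebra ${\sf E}_\kappa^n$ of polynomials in the $\kappa$-jets of curves
in $\C^n$ which are invariant under reparametrization is known to be finitely
generated for $\kappa\leqslant4$ and for $(n,\kappa)=(2,5)$. The last two cases
were obtained by Merker, with an algorithm which stops exactly when the algebra
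is finitely generated.

For jets of order 6, we prove that finite generation fails in every dimension
$n\geqslant2$. One explicit bi-invariant of weight 27 defines a K3 surface of
Picard number 20, and the invariants which it does not divide have degrees
spanning a non-polyhedral cone.

A second, shorter argument treats order 7 in dimension $n\geqslant6$ and all
higher orders in dimension $n\geqslant2$. In particular,
${\sf E}_\kappa^\kappa$ is not finitely generated for any $\kappa\geqslant6$.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{13cm}\footnotesize
\centerline{\bf Table of contents}\smallskip
1. Introduction\\
2. Reductions and order of vanishing along $\{f_1'=0\}$\\
3. Bi-invariants of jet level $\kappa=6$ as sections on a threefold\\
4. A bi-invariant of weight 27 and its K3 surface\\
5. The N\'eron-Severi lattice\\
6. A conic of nef classes\\
7. Infinite generation in dimension $n=2$ for jet level $\kappa=6$\\
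8. Jet levels $\kappa\geqslant7$
\end{minipage}
\end{center}

\section*{\S1. Introduction}

A standard approach to the conjectures of Kobayashi and of Green-Griffiths
starts by producing algebraic differential equations satisfied by all entire
curves in a projective manifold. Demailly \cite{dem} proposed to use equations
which do not depend on the parametrization of the curve. To count them, one
would like generators and relations for the algebra that they form in a fibre
of the jet bundle.

\subsection*{The Demailly-Semple algebra}
Let $W:=t\,\C[t]/(t^{\kappa+1})$. The group ${\sf G}_\kappa$ of jets
$\phi(t)=t+\phi_2t^2+\cdots+\phi_\kappa t^\kappa$ acts linearly on $W$ by
composition, and a $\kappa$-jet of curve in $\C^n$ is an element
$(f_1,\dots,f_n)$ of $W^n$. The {\sl Demailly-Semple algebra} is:
\[
{\sf E}_\kappa^n:=\C[W^n]^{{\sf G}_\kappa}.
\]
It is graded by the degree in each $f_i$ and by the {\sl weight}, the
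coefficient of $t^j$ in $f_i$ having weight $j$. Its elements which are also
fixed by all substitutions $f_i\mapsto f_i+\sum_{j<i}u_{ij}f_j$ are the
{\sl bi-invariants}. They form a subalgebra ${\sf UE}_\kappa^n$. Since
${\sf G}_\kappa$ is unipotent, Hilbert's finiteness theorem does not apply.

\subsection*{Known cases}
Finite systems of generators were given by Demailly \cite{dem} for $\kappa=2$
and by Rousseau \cite{rou} for $\kappa=3$. Merker \cite{mer1,mer2} devised an
algorithm which produces all invariants, and showed that it stops for
${\sf E}_4^4$ and for ${\sf E}_5^2$. By polarization, the first of these
results covers order 4 in every dimension (see \cite[\S8]{div}).

Finite generation for all $n$ and $\kappa$, often called Demailly's conjecture,
was announced by B\'erczi and Kirwan in \cite{bk1}, and again in the preprint
\cite{bk2}, which reports gaps in the first proof. Their later article
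\cite{bk3} proves a weaker statement, in which the linearization is twisted by
a suitable character. The theorem below contradicts the two announcements, but
not \cite{bk3}.

\subsection*{Main result}
For plane curves, finite generation fails at the very first order beyond
Merker's ${\sf E}_5^2$.

\begin{theorem}
Neither ${\sf E}_\kappa^n$ nor ${\sf UE}_\kappa^n$ is finitely generated in
the following cases:
\[
\boxed{\ \kappa=6,\ n\geqslant2;\qquad
\kappa=7,\ n\geqslant6;\qquad
\kappa\geqslant8,\ n\geqslant2.\ }
\]
\end{theorem}

Thus Merker's algorithm never stops in these cases. It also follows that
${\sf G}_\kappa$ is not a Grosshans subgroup of ${\sf SL}(W)$ for any
$\kappa\geqslant6$, since such a subgroup has finitely generated invariants in
every ${\sf SL}(W)$-module. The substance of the theorem lies in the orders 6
and 7. The higher orders need only a few more lines and are included for
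completeness.

We do not reach a complete classification. For $n\geqslant2$, the cases left
open are $\kappa=5$ with $n\geqslant3$, and $\kappa=7$ with $n\leqslant5$. On
the diagonal $n=\kappa$, only ${\sf E}_5^5$ remains undecided.

\subsection*{A K3 surface behind the jets of order 6}
We identify ${\sf UE}_6^2$ with the ring of all sections of all divisor classes
on a toric threefold blown up at one point. This threefold contains an
anticanonical K3 surface $S$, whose N\'eron-Severi lattice we determine exactly.
We then find an arc of conic made of classes which, after correction along two
curves, are nef on $S$. Sections not vanishing on $S$ exist in directions
arbitrarily close to this arc, but not along one of its tangent lines. A
finitely generated algebra cannot behave in this way. All the calculations can
be checked by hand.

Several ideas are borrowed. The rational expression of the bi-invariants comes
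from \cite{rou,mer2}. Reading a ring of unipotent invariants on a blown-up
variety goes back to Nagata \cite{nag} and Mukai \cite{muk}. Exploiting the
round cone of a surface lying in a threefold is due to Cutkosky \cite{cut}, and
K\"uronya \cite{kur} did so with a K3 surface. The argument of \S8 is a variant
of Zariski's \cite{zar}, which uses a non-torsion line bundle on a curve of
genus one; compare \cite{cltu} for blown-up toric surfaces.

\section*{\S2. Reductions and order of vanishing along $\{f_1'=0\}$}

\subsection*{Three consequences of finite generation}
If a reductive group acts rationally on a finitely generated algebra, the
invariants of a maximal unipotent subgroup are finitely generated
(Had\v{z}iev, Grosshans; see \cite[\S9]{gro}). So if ${\sf E}_\kappa^n$ is
finitely generated, ${\sf UE}_\kappa^n$ is too.

Next, for $n'\leqslant n$, setting $f_{n'+1}=\cdots=f_n=0$ maps
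${\sf UE}_\kappa^n$ onto ${\sf UE}_\kappa^{n'}$. It therefore suffices to treat
${\sf UE}_6^2$, ${\sf UE}_7^6$, and ${\sf UE}_\kappa^2$ for $\kappa\geqslant8$.
Each time, we shall contradict the following.

\begin{fact}
Let $\mathfrak p$ be a prime ideal in a finitely generated $\Z^3$-graded
algebra. The convex cone generated by the degrees of the homogeneous elements
outside $\mathfrak p$ is rational polyhedral, hence closed. Each of its
rational points has a positive multiple which is such a degree.
\end{fact}

Indeed, choose finitely many homogeneous generators. Any homogeneous element
outside $\mathfrak p$ has the degree of some monomial in the generators lying
outside $\mathfrak p$, and all these monomials lie outside $\mathfrak p$.

\subsection*{Rational expression of the bi-invariants}
Write $f_1=\sum p_jt^j$ and $f_2=\sum q_jt^j$. Where $p_1\neq0$, define
$\alpha_1,\dots,\alpha_\kappa$ by $f_2=\sum\alpha_jf_1^j$. The function
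$\alpha_j$ has weight $0$, degree $-j$ in $f_1$ and degree $1$ in $f_2$.
Reparametrizing by $f_1^{-1}$, and noting that $f_2\mapsto f_2+uf_1$ only
translates $\alpha_1$, one gets \cite[\S5 and \S7]{mer2}:
\begin{equation}\label{rational}
{\sf UE}_\kappa^2=\C\big[p_1^{\pm1},\alpha_2,\dots,\alpha_\kappa\big]\cap\C[W^2].
\end{equation}
An element of the first ring belongs to the second exactly when its order along
$\{p_1=0\}$ is nonnegative.

\subsection*{A transversal slice}
The map $(\phi,\lambda,\varepsilon)\mapsto\lambda\,(2\varepsilon t+t^2)\circ\phi$
from ${\sf G}_\kappa\times\C^*\times\C$ to $W$ is a submersion along
$\varepsilon=0$, and it pulls $p_1$ back to $2\lambda\varepsilon$. Consider an
invariant rational function which is homogeneous in $f_1$. Its order along
$\{p_1=0\}$ is therefore its order in $\varepsilon$ after substituting
$f_1=2\varepsilon t+t^2$, the other arguments staying generic.

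On this slice, $t+\varepsilon=\varepsilon(1+f_1/\varepsilon^2)^{1/2}$. Take as
coordinates for $f_2$ the numbers $c_e$ such that
$f_2=\sum_{e=1}^\kappa c_e\big((t+\varepsilon)^e-\varepsilon^e\big)$. Then:
\begin{equation}\label{slice}
\alpha_j=\varepsilon^{-2j}\sum_{e=1}^\kappa\binom{e/2}{j}\,c_e\,\varepsilon^e.
\end{equation}

\section*{\S3. Bi-invariants of jet level $\kappa=6$ as sections on a threefold}

\subsection*{A toric threefold}
Give the bidegree $(1,i)$ to each of five variables $y_i$,
$0\leqslant i\leqslant4$. A bihomogeneous polynomial of bidegree $(d,a)$ will
be said to have {\sl type} $(d,a)$. The corresponding action of $(\C^*)^2$ has
the projective quotient:
\[
X_0:=\big\{(y_0,y_1)\neq0,\ (y_2,y_3,y_4)\neq0\big\}\big/(\C^*)^2.
\]
Its divisor class group is $\Z^2$, and the sections of the class $(d,a)$ are
the polynomials of that type. Its nef cone is $d\leqslant a\leqslant2d$. The
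divisors $D_i=\{y_i=0\}$ satisfy $D_0D_1=0$, $D_2D_3D_4=0$ and
$D_1D_2D_3=\frac14$, whence:
\begin{equation}\label{cube}
(d,a)^3=\tfrac1{24}\big(a^3-4(a-d)^3\big).
\end{equation}
For $i\leqslant1<j$, the chart $y_i=y_j=1$ is $\C^3/\mu_{j-i}$, where $y_l$ has
weight $l-i$. We denote its origin by $o_{ij}$.

On the smooth open set $\{y_1y_2y_3y_4\neq0\}\simeq\C\times(\C^*)^2$, we have
the coordinates:
\[
A:=\frac{y_0y_4}{y_2^2},\qquad B:=\frac{y_1y_3}{y_2^2},\qquad
V:=\frac{y_1^2y_4}{y_2^3}.
\]
We center them at the point $(1,1,1,1,1)$ by setting:
\[
B=1+3w,\qquad A=1+28w+z,\qquad V=1+7w+r.
\]
Let $v$ be the monomial valuation with $v(w)=2$, $v(z)=3$, $v(r)=4$. It applies
to bihomogeneous polynomials after division by a monomial of the same type.

\subsection*{The weighted blow-up}
Let $X\to X_0$ be the corresponding weighted blow-up, with exceptional divisor
$E$. Near $E=\{e=0\}$, we use homogeneous coordinates $(e,w',z',r')$ of weights
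$(-1,2,3,4)$, where $w=e^2w'$, $z=e^3z'$, $r=e^4r'$. We regard $X$ either as a
projective variety or as a smooth orbifold.

Denote by $(d,a,b)$ the pull-back of $(d,a)$ minus $bE$. These classes form the
divisor class group $\Lambda\simeq\Z^3$ of $X$. The sections of $(d,a,b)$ are
the polynomials ${\sf P}$ of type $(d,a)$ with $v({\sf P})\geqslant b$, and:
\begin{equation}\label{cubeX}
(d,a,b)^3=\tfrac1{24}\big(a^3-4(a-d)^3-b^3\big),\qquad -K_X=(5,10,8).
\end{equation}

\begin{proposition}\label{cox}
${\sf UE}_6^2$ is isomorphic to $\bigoplus_{D\in\Lambda}H^0(X,D)$.
\end{proposition}

\begin{proof}
Set $Y_i:=\alpha_{i+2}\big/\binom{1/2}{i+2}$. By \eqref{slice}, we have
$Y_i=c_1\varepsilon^{-3-2i}\,y_i(\varepsilon)$, with:
\[
y_i(\varepsilon)=1+\frac{\zeta_2\,\varepsilon^2}{2i+1}
+\delta_{i0}\,\zeta_3\,\varepsilon^3
+\frac{\zeta_4\,\varepsilon^4}{4i^2-1}+{\rm O}(\varepsilon^5).
\]
Here $\zeta_j$ is a nonzero constant multiple of $c_{j+1}/c_1$, and
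$\delta_{i0}$ is the Kronecker symbol. The coefficients of
$\zeta_2\varepsilon^2$ in $A,B,V$ are $\frac8{315}(28,3,7)$. The term
$\zeta_3\varepsilon^3$ occurs in $A$ only. The coefficients of
$\zeta_4\varepsilon^4$ in $B$ and $V$ are $\frac{72}{315}$ and
$\frac{152}{315}$. Hence:
\[
w=\tfrac8{315}\,\zeta_2\,\varepsilon^2+\cdots,\qquad
z=\zeta_3\,\varepsilon^3+\cdots,\qquad
r=\big(-\tfrac{16}{315}\,\zeta_4+{\sf const}\cdot\zeta_2^2\big)\varepsilon^4+\cdots.
\]
The three leading coefficients are algebraically independent, so
${\sf P}(y(\varepsilon))$ has order exactly $v({\sf P})$. If ${\sf P}$ has type
$(d,a)$, it follows that $p_1^{3d+2a-b}\,{\sf P}(Y)$ is a polynomial if and
only if $v({\sf P})\geqslant b$. By \eqref{rational}, every homogeneous
bi-invariant is of this form, in a unique way.
\end{proof}

\subsection*{Three nef classes}
The classes $H:=(1,2,0)$ and $H':=(1,1,0)$ are nef, being pulled back from nef
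classes of $X_0$.

\begin{lemma}\label{Lnef}
The class $L:=(3,3,2)$ is nef.
\end{lemma}

\begin{proof}
The polynomial $y_0y_2-y_1^2$ is a monomial times $A-V$, so its valuation is
exactly 2. As $w$ is the only monomial of valuation 2, there is a constant
$\gamma$ such that:
\[
y_0y_2-y_1^2,\qquad y_0^2y_3-y_1^3,\qquad
y_0^3y_4-y_1^4-\gamma\,y_1^2(y_0y_2-y_1^2)
\]
are sections of $(2,2,2)$, $(3,3,2)$ and $(4,4,3)$. They have no common zero
outside $E$. Moreover, $L$ is a positive multiple of any one of these three
classes plus a nonnegative multiple of $E$. So $L$ is nonnegative on all curves
not contained in $E$. On $E$, it is ample.
\end{proof}

\section*{\S4. A bi-invariant of weight 27 and its K3 surface}

\subsection*{The quintic}
Consider the polynomial of type $(5,10)$:
\[
\boxed{
\begin{aligned}
\Sigma:={}&3y_0\,(y_2y_4-y_3^2)\,(3y_0y_4-56y_1y_3+50y_2^2)\\
&+9y_1^2y_4\,(16y_1y_3-15y_2^2)
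-y_2\,(296y_1^2y_3^2-430y_1y_2^2y_3+143y_2^4).
\end{aligned}}
\]
Set $c:=V-B^2=w+r-9w^2$ and $h:=432w^2-243w-1$. Expanding
$\Phi:=V\Sigma/(9y_2^5)$ gives successively:
\begin{align}
\Phi&=c\,A\,(A-2-56w)+V\big((1+48w)V-1-54w-296w^2\big)\notag\\
&=c\,z^2+(1+48w)\,r^2-408\,w^2r+7056\,w^4\label{phi1}\\
&=c\,z^2+(1+48w)\,c^2+2wh\,c+w^2(1+3w)^2(1+432w).\label{phi2}
\end{align}
By \eqref{phi1}, $v(\Sigma)=8$. Thus $p_1^{27}\,\Sigma(Y)$ is a bi-invariant,
and $\Sigma$ defines a divisor:
\[
S\in\vert-K_X\vert
\]
which does not contain $E$. No $y_i$ divides $\Sigma$, and \eqref{phi2} is
irreducible by Eisenstein's criterion at $c$, applied in the variable $1/z$.
Hence $S$ is reduced and irreducible.

\subsection*{Orbifold points}
The curve $S\cap E$ has the equation:
\[
w'z'^2+r'^2-408\,w'^2r'+7056\,w'^4=0,
\]
whose gradient vanishes only at the origin. So $S$ is smooth along $E$ as an
orbifold.

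The points of $X$ with nontrivial stabilizer are $o_{03}$, $o_{13}$, $o_{14}$,
the point $o_E:=\{e=w'=r'=0\}$, and the points of the two curves
$\{y_1=y_3=0\}$ and $\{e=z'=0\}$. Nine of them lie on $S$:
\[
\begin{array}{l|l|c|c}
\text{point}&\text{equation}&\text{type}&(d,a,b)\vert_S\text{ Cartier iff}\\ \hline
o_{03}&168y_1-9y_4+\cdots&{\sf A}_2&3\mid a\\
o_{14}&144y_3+\cdots&{\sf A}_2&3\mid a-d\\
\text{two on }y_1=y_3=0&9A^2+150A-143&{\sf A}_1&2\mid a\\
\text{two on }e=z'=0&r'^2-408w'^2r'+7056w'^4&{\sf A}_1&2\mid b\\
o_{13}&168y_0-296y_2+144y_4+\cdots&{\sf A}_1&\\
o_{04}&9y_2+\cdots&{\sf A}_3&\\
o_E&w'+\cdots&{\sf A}_2&
\end{array}
\]
In the third and fourth lines, the equation is restricted to the curve in
question, and it has two simple real roots. At each of the nine points, $S$ is
smooth in the orbifold chart, and the stabilizer $\mu_m$ acts on two real local
coordinates of $S$ with weights $(1,-1)$. This gives the type ${\sf A}_{m-1}$.
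It also shows that every exceptional curve above these points is stable under
complex conjugation. The last column, filled in only where it will be needed,
says when the stabilizer acts trivially on the line bundle.

Elsewhere, $S$ is a hypersurface in a smooth threefold. By adjunction, $S$ is
Gorenstein with trivial dualizing sheaf.

\subsection*{An elliptic fibration}
Set ${\sf x}:=-(1+48w)\,c$ and ${\sf y}:={\sf x}z$. By \eqref{phi2}, $S$ is
birational over $\Q$ to:
\begin{equation}\label{weier}
{\sf y}^2={\sf x}\,\big({\sf x}^2-2wh\,{\sf x}+w^2g\big),\qquad
g:=(1+48w)(1+432w)(1+3w)^2.
\end{equation}
One checks the identity:
\begin{equation}\label{hg}
h^2-g=6912\,w^2\,(5-49w).
\end{equation}
So the discriminant of \eqref{weier} is a constant multiple of
$w^8g^2(5-49w)$, and \eqref{weier} is the minimal Weierstrass equation of an
elliptic K3 surface with singular fibres:
\[
\begin{array}{c|cccccc}
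w&0&\infty&-1/3&-1/48&-1/432&5/49\\ \hline
\text{fibre}&{\rm I}_2^*&{\rm I}_1^*&{\rm I}_4&{\rm I}_2&{\rm I}_2&{\rm I}_1
\end{array}
\]
Let $\widetilde S$ be the minimal resolution of the normalization of $S$.
Because $\omega_S$ is trivial, $K_{\widetilde S}=-\Delta$ for an effective
divisor $\Delta$, which vanishes only if $S$ is normal with Du Val
singularities. Because $p_g(\widetilde S)=1$, we must have $\Delta=0$. Thus
$\widetilde S$ is the K3 surface \eqref{weier}.

\subsection*{Two rational curves}
Let $C_1$ and $C_2$ be the strict transforms in $X$ of the closed curves
parametrized by:
\begin{align*}
C_1:&\quad y=\big(1,\ 1-\tfrac12\lambda,\ 1-\lambda,\
1-\tfrac32\lambda+\tfrac3{14}\lambda^2,\ 1-2\lambda+\tfrac23\lambda^2\big),\\
C_2:&\quad y=(\lambda,1,1,1,1).
\end{align*}

\begin{lemma}\label{curves}
The curves $C_1$ and $C_2$ are disjoint smooth rational orbifold curves
contained in $S$, and the orbifold $S$ is smooth along them. Their only
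orbifold points are $o_{13}\in C_1$ and $o_{04},o_E\in C_2$. For $D=(d,a,b)$:
\[
D\cdot C_1=\frac{a+d}2-b,\qquad D\cdot C_2=d-\frac a4-\frac b3.
\]
On $S$, one has $C_1^2=-\frac32$ and $C_2^2=-\frac7{12}$.
\end{lemma}

\begin{proof}
On $C_1$, substitution gives:
\[
w=-\frac{\lambda^2(1+3\lambda)}{84(1-\lambda)^2},\qquad
z=\frac{\lambda^3}{(1-\lambda)^2},\qquad
r=-\frac{\lambda^4}{12(1-\lambda)^3}.
\]
So at $\lambda=0$, the curve crosses $E$ transversally at a point with trivial
stabilizer. For $\lambda\in\C^*$, it meets no orbifold point, and it is
embedded because $\lambda$ is recovered as a quotient of the quadrics:
\[
3y_0y_4-28y_1y_3+25y_2^2=3\lambda^3,\qquad y_0y_4-y_2^2=-\tfrac13\lambda^2.
\]
Near $\lambda=\infty$, put $\lambda=\theta^{-2}$ and multiply $y_i$ by
$\theta^{i+1}$. This gives a smooth branch through $o_{13}$ with $y_0=\theta$.
Hence $D_0$, $D_1$, $E$ have degrees $\frac12$, $1$, $1$ on $C_1$.

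The curve $C_2$ is $\{w=r=0\}$. It is the $e$-axis at $o_E$, and it is
$(1,\theta^3,\theta^2,\theta,1)$ at $o_{04}$. Hence $D_0$, $D_4$, $E$ have
degrees $1$, $0$, $\frac13$ on $C_2$. These descriptions show that the two
curves are disjoint, and they give the two formulas. In particular
$S\cdot C_1=-\frac12$ and $S\cdot C_2=-\frac16$, so both curves lie in $S$.

Next, $S$ is smooth wherever $y_1y_2y_3y_4\,z\neq0$. Indeed, use \eqref{phi2}
in the coordinates $(w,c,z)$. At a singular point, $\partial_z\Phi=0$ forces
$c=0$. Then $\Phi=\partial_w\Phi=0$ forces $w=0$, since $1+3w=B\neq0$. But then
$\partial_c\Phi=z^2\neq0$.

It remains to examine the points of $C_1$ where $\lambda$ is a root of some
$y_i$. These roots are real and nonzero, whereas on $C_1$:
\[
\frac{\partial\Sigma}{\partial y_0}
=6\,(y_2y_4-y_3^2)(3y_0y_4-28y_1y_3+25y_2^2)
=-\tfrac3{98}\,\lambda^5\,(7+14\lambda+27\lambda^2)
\]
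has no nonzero real root.

Finally, the strict transform of $C_i$ in $\widetilde S$ is a $(-2)$-curve.
Above each of its orbifold points, it meets one end of the exceptional chain
transversally. Thus $C_1^2=-2+\frac12$ and $C_2^2=-2+\frac34+\frac23$.
\end{proof}

\section*{\S5. The N\'eron-Severi lattice}

\subsection*{Classes coming from the threefold}
Let $R\subset\NS(\widetilde S)$ be spanned by the strict transforms of $C_1$
and $C_2$ and by the exceptional curves above the nine points. The curve $C_1$
extends the ${\sf A}_1$ at $o_{13}$, and $C_2$ joins the ${\sf A}_3$ at
$o_{04}$ to the ${\sf A}_2$ at $o_E$. So $R$ is the negative definite root
lattice:
\[
R={\sf A}_6\oplus{\sf A}_2^{\oplus3}\oplus{\sf A}_1^{\oplus4},\qquad
{\rm rk}\,R=16,\qquad\vert\det R\vert=3024.
\]
For $D\in\Lambda_\R$, let $D^\natural$ be the pull-back to $\widetilde S$ of:
\[
D\vert_S-\frac{D\cdot C_1}{C_1^2}\,C_1-\frac{D\cdot C_2}{C_2^2}\,C_2.
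\]
This class is orthogonal to $R$. We set
$\langle D,D'\rangle:=21\,D^\natural\cdot D'^\natural$, and we introduce new
integral coordinates on $\Lambda$:
\[
x:=5d-3b,\qquad\beta:=2b-3d,\qquad u:=a-2d,
\]
so that $d=2x+3\beta$ and $b=3x+5\beta$. By \eqref{cubeX} and
Lemma~\ref{curves}:
\[
(D^\natural)^2=\frac{4x^2-10\beta^2-5u^2}{12}+\frac{(\beta-u)^2}6
+\frac{(2\beta+3u)^2}{84},
\]
that is to say:
\[
\boxed{\ \langle D,D\rangle=7x^2-13\beta^2-4\beta u-3u^2.\ }
\]
This form has signature $(1,2)$ and determinant 245.

Each $D\in\Lambda$ is Cartier on $S$ away from the nine points, so it defines an
element of $\NS(\widetilde S)/R$. Let $M\subset\NS(\widetilde S)$ be the inverse
image of the subgroup so obtained. Then $M/R\simeq\Lambda$, and the orthogonal
projection of $M$ to $R^\perp$ is $\Lambda^\natural$. Therefore:
\[
{\rm rk}\,M=19,\qquad\vert\det M\vert=3024\cdot\frac{245}{21^3}=80.
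\]
The space $M_\Q$ is spanned by divisors which are stable under complex
conjugation.

\subsection*{The Mordell-Weil group}
We recall what we need from Shioda's theory \cite{shi,ss} for an elliptic K3
surface with zero section $O$. The Mordell-Weil group is the quotient of $\NS$
by the trivial lattice, which is spanned by $O$ and the fibre components. Its
torsion embeds in the component group of any additive fibre. The {\sl height}
of a section $P$ is minus the square of its projection orthogonal to the
trivial lattice. If $P$ does not meet $O$, the height is 4 minus a sum of local
terms. The $j$-th component of a fibre ${\rm I}_m$ contributes $j(m-j)/m$. In a
fibre ${\rm I}_m^*$, the near component contributes 1 and the far ones
contribute $1+m/4$. These correspond respectively to the simple root and to the
double root of the rescaled cubic.

\begin{proposition}\label{NS}
If a class of $\NS(\widetilde S)$ does not belong to $M$, its component
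orthogonal to $M$ has square at most $-3$.
\end{proposition}

\begin{proof}
The trivial lattice of \eqref{weier} has rank 18 and determinant $\pm256$.
Besides the 2-torsion section $T=(0,0)$, there are the sections:
\begin{align*}
P_1:&\quad{\sf x}=(1+48w)(1+3w)^2,&&{\sf y}=(1+28w)\,{\sf x},\\
P_2:&\quad{\sf x}=-27w^2(56w-3)^2,&&{\sf y}=\sqrt{-27}\;w^2(56w-3)(1-\psi),
\end{align*}
where $\psi:=1728\,w^2(5-49w)$. The first one is the solution $V=0$,
$A=2+56w$ of $\Phi=0$. For the second one, ${\sf x}-wh=w(1+\psi)$, so that
\eqref{hg} gives:
\[
{\sf x}^2-2wh\,{\sf x}+w^2g=w^2(1+\psi)^2-4w^2\psi=w^2(1-\psi)^2.
\]
Neither section meets $O$.

At $w=0$, the cubic rescaled by ${\sf X}={\sf x}/w$ is
${\sf X}({\sf X}+1)^2$. At $w=\infty$, the cubic rescaled by
${\sf X}={\sf x}/w^3$ is ${\sf X}({\sf X}-432)^2$. Thus $P_1$ meets a far
component at $\infty$, the component $j=2$ at $-1/3$, the component $j=1$ at
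$-1/48$, and the identity component elsewhere. The section $P_2$ meets the near
component at $0$ and the identity component elsewhere. Their heights are:
\[
4-\tfrac54-1-\tfrac12=\tfrac54\qquad\text{and}\qquad4-1=3.
\]
Complex conjugation fixes $P_1$ and sends $P_2$ to $-P_2$, so these sections
are orthogonal. As the Picard number is at most 20, the Mordell-Weil rank is 2.
The torsion embeds in both $(\Z/2)^2$ and $\Z/4$, so it is generated by $T$.

The trivial lattice, $T$, $P_1$ and $P_2$ span a sublattice of determinant
$\pm256\cdot\frac54\cdot3/2^2=\pm240$. Its index in $\NS(\widetilde S)$
therefore divides 4. Now consider the component groups at $w=0$, $-1/48$,
$-1/432$, all killed by 2. The images of $P_1$, $P_2$, $T$ in their product
are $(0,1,0)$, $(\text{nonzero},0,0)$ and $(*,1,1)$, which are independent.
So the index is odd, and $P_1,P_2,T$ generate the Mordell-Weil group.

Let $M_1\subset\NS(\widetilde S)$ be the inverse image of the subgroup
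generated by $P_1$ and $T$. It contains every divisor class fixed by
conjugation, hence it contains $M$. It has rank 19 and determinant
$\pm256\cdot\frac54/2^2=\pm80$, so $M=M_1$. A class in which $P_2$ has
coefficient $m$ has a component of square $-3m^2$ orthogonal to $M$.
\end{proof}

\section*{\S6. A conic of nef classes}

\subsection*{Projections of curves}
To an irreducible curve $C\subset\widetilde S$, attach the vector
$\xi\in\Lambda_\Q$ such that $\xi^\natural$ is the orthogonal projection of $C$
to $\Lambda_\Q^\natural$. Then $21\,C\cdot D^\natural=\langle\xi,D\rangle$ for
all $D$. Call {\sl root} any vector of $\Lambda$ of norm $-7$, $-10$ or $-14$.

\begin{lemma}\label{roots}
If $\langle\xi,\xi\rangle<0$, then $\xi$ or $\xi/2$ is a root.
\end{lemma}

\begin{proof}
Write $C=\xi^\natural+\eta+\eta'$, with $\eta\in R_\Q$ and $\eta'\perp M$. The
first term has negative square, and the other two have nonpositive squares. So
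$C^2=-2$, and Proposition~\ref{NS} gives $C\in M$. Thus $\eta'=0$,
$\xi\in\Lambda$, the vector $\eta$ lies in the dual lattice $R^*$, and:
\[
N:=-\langle\xi,\xi\rangle=42-21\,\vert\eta^2\vert>0.
\]
We list the possible contributions of the summands of $R$ to
$21\vert\eta^2\vert<42$. The summand ${\sf A}_6$ contributes $0$, $18$, $30$ or
$36$. Each ${\sf A}_2$ contributes $0$ or $14$, and each ${\sf A}_1$
contributes $0$ or $21/2$. At the six points in the first four lines of the
table of \S4, the contribution vanishes exactly when $\xi\vert_S$ is Cartier.
In particular, the ${\sf A}_1$ contribute in pairs.

Suppose that no ${\sf A}_2$ contributes. Then $N\in\{42,24,21,12,6,3\}$.
Moreover $3\mid a$ and $3\mid d$, so $3\mid x$ and $3\mid u$. Since $3\mid N$,
also $3\mid\beta$. But then $9\mid N$, which is false.

Hence $N\in\{7,10,14,28\}$. If $N=28$, no ${\sf A}_1$ contributes, so $a$ and
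$b$ are even. This means that $u$ is even and that $x\equiv\beta\bmod2$. If $x$
and $\beta$ were odd, we would get $N\equiv2\bmod4$. So $\xi/2\in\Lambda$, and
it has norm $-7$.
\end{proof}

\subsection*{Three inequalities for roots}
Introduce the linear forms:
\[
k:=3x-4\beta-u,\qquad k':=58x-79\beta-11u,\qquad l:=-49x+67\beta+13u,
\]
and note that $k'\equiv k\bmod5$. For any vector of norm $-N$, one has the four
identities:
\begin{align}
3N&=(3u+2\beta)^2+35\beta^2-21x^2,\label{i1}\\
13N&=(13\beta+2u)^2+35u^2-91x^2,\label{i2}\\
9N&=7k^2+5(\beta-2u)^2-42kx,\label{i3}\\
5N&=l^2-14kk'.\label{i4}
\end{align}

\begin{lemma}\label{positive}
Every root $\xi$ with $\langle\xi,H\rangle\geqslant0$ satisfies $x\geqslant1$,
$k\geqslant1$ and $k'\geqslant1$.
\end{lemma}

\begin{proof}
We first find the roots with $\vert x\vert\leqslant2$. By \eqref{i1}, the
number $(3u+2\beta)^2+35\beta^2$ is then one of $21$, $30$, $42$, $51$, $63$,
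$105$, $114$, $126$. Only $51=4^2+35$ is of this form. So these roots satisfy:
\begin{equation}\label{small}
x=\pm1,\qquad(\beta,u)=\pm(1,-2).
\end{equation}

Suppose $x\leqslant0$. As $\langle\xi,H\rangle=35x+3(13\beta+2u)$, we get
$13\beta+2u\geqslant\frac{35}3\vert x\vert$. Then \eqref{i2} gives
$\frac{406}9x^2\leqslant13N\leqslant182$, so $\vert x\vert\leqslant2$. By
\eqref{small}, $x=-1$ and $13\beta+2u=\pm9<\frac{35}3$, a contradiction. Hence
$x\geqslant1$.

If $k=0$, then \eqref{i3} reads $9N=5(\beta-2u)^2$, which is impossible for
$N=7,10,14$. If $k\leqslant-1$, it gives $42x+7\leqslant126$, so $x\leqslant2$.
But the two roots \eqref{small} with $x=1$ have $k=1$ and $k=5$. Hence
$k\geqslant1$.

If $k'=0$, then \eqref{i4} makes $5N$ a square, which it is not. If $k'<0$, it
gives $k\vert k'\vert\leqslant5$. As $5$ divides $k+\vert k'\vert$, this forces
$k\vert k'\vert=4$. Then $l^2=5N-56\in\{-21,-6,14\}$, which is absurd. Hence
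$k'\geqslant1$.
\end{proof}

\subsection*{The conic}
By \eqref{i4}, the forms $k,k',l$ are coordinates on $\Lambda_\Q$. For
$s\in\R$, define the class $F_s$ by:
\[
(k,k',l)=(5,\,s^2,\,s).
\]
The class $F_0$ has $(x,\beta,u)=(58,43,-3)$, that is,
$(d,a,b)=(245,487,389)$.

\begin{proposition}\label{conic}
The class $F_s^\natural$ is nef on $\widetilde S$ for every $s\in\R$.
\end{proposition}

\begin{proof}
The class $H^\natural$ is nef. Indeed, on $S$ it is a nef class plus a
nonnegative combination of $C_1$ and $C_2$, and it is orthogonal to these two
curves. Moreover $\langle H,H\rangle=58>0$. We also have
$5\langle F_s,F_s\rangle=69s^2\geqslant0$, $F_s\neq0$ and
$\langle F_0,H\rangle>0$. So all the $F_s$ lie in the half $\mathcal C$ of the
cone $\{\langle D,D\rangle\geqslant0\}$ which contains $H$.

Let $C$ be an irreducible curve. Its vector satisfies
$\langle\xi,H\rangle\geqslant0$. If $\langle\xi,\xi\rangle\geqslant0$, then
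$\xi\in\mathcal C$, whence $\langle\xi,F_s\rangle\geqslant0$. Otherwise, by
Lemma~\ref{roots}, we may assume that $\xi$ is a root. By Lemma~\ref{positive}
and \eqref{i4}, its coordinates satisfy $k,k'\geqslant1$ and
$l^2\leqslant14kk'+70\leqslant84kk'$. Consequently:
\[
5\langle\xi,F_s\rangle=7ks^2+35k'-ls
\geqslant\big(\sqrt{980\,kk'}-\sqrt{84\,kk'}\,\big)\,\vert s\vert\geqslant0.
\qedhere
\]
\end{proof}

\section*{\S7. Infinite generation in dimension $n=2$ for jet level $\kappa=6$}

Let $\mathcal K\subset\Lambda_\R$ be the convex cone generated by the classes
which have a section not vanishing identically on $S$. Such a class restricts
to an effective class on $S$. Since $F_s^\natural$ is nef and orthogonal to
$R$, we obtain:
\begin{equation}\label{upper}
\langle D,F_s\rangle\geqslant0\qquad\text{for all }D\in\mathcal K
\text{ and all }s\in\R.
\end{equation}

\subsection*{From the surface back to the threefold}
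Conversely, we need to produce sections. The obstacle is that our classes are
negative on $C_1$ and $C_2$, and we remove it by blowing up suitable
thickenings of these curves.

\begin{proposition}\label{lift}
Let $D=G+\tau S$, where $G\in\Lambda_\Q$ is nef and $\tau\in\Q_{>0}$. Assume
that $D\cdot C_i<0$ for $i=1,2$ and that $D^\natural$ is nef. Then $D$ belongs
to the closure of $\mathcal K$.
\end{proposition}

\begin{proof}
We first work on the orbifold. We claim that the Cartier divisor $C_i$ of $S$
extends to a Cartier divisor of every thickening $jS$. Local extensions from
$jS$ to $(j+1)S$ form a torsor under
$\mathcal N_{C_i/S}\otimes\mathcal O(-jS)$. As $\omega_S$ is trivial,
$\mathcal N_{C_i/S}=\omega_{C_i}$. By Serre duality, the obstruction lies in
the dual of $H^0(C_i,\mathcal O(jS))$. This space is zero because
$S\cdot C_i<0$, and the claim follows.

Now set:
\[
\tau_i:=\frac{D\cdot C_i}{S\cdot C_i},\qquad
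\sigma_i:=\frac{D\cdot C_i}{C_i^2}.
\]
These numbers are positive, and $\tau_i\leqslant\tau$ because $G$ is nef. After
rescaling $D$, we may assume that they are integers divisible by 12.

In an orbifold chart, let $\varphi$ be an equation of $S$, and let $\chi$ lift
an equation of the extension of $C_i$ to $\tau_iS$. Choose both to be
eigenfunctions of the stabilizer. The local ideals
$(\varphi^{\tau_i},\chi^{\sigma_i})$ glue together. Their generators are
invariant, since all stabilizers have order dividing 12. We thus get an ideal
sheaf $\mathfrak a_i$ on the variety $X$, with zero set $C_i$, which is locally
generated by a regular sequence of two elements.

Let $\pi:\widehat X\to X$ be the blow-up of $\mathfrak a_1\mathfrak a_2$, with
exceptional Cartier divisors $Z_1$ and $Z_2$. Locally above $C_i$, it is the
hypersurface $\{\varphi^{\tau_i}T_0=\chi^{\sigma_i}T_1\}$ of $X\times\P^1$, and
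the divisor $\pi^*(\tau_iS)-Z_i$ is $\{T_1=0\}$. This has three consequences:
the strict transform $\widehat S$ is isomorphic to $S$; the divisor $Z_i$ cuts
$\sigma_iC_i$ on it; and above a neighborhood of $C_i$, the divisor
$\pi^*(\tau_iS)-Z_i$ is effective with support $\widehat S$.

We show that $\widehat D:=\pi^*D-Z_1-Z_2$ is nef. Let $\Gamma\subset\widehat X$
be an irreducible curve.

\smallskip$\bullet$ If $\Gamma\subset\widehat S$, then
$\widehat D\cdot\Gamma\geqslant0$, because $\widehat D\vert_{\widehat S}$ pulls
back to $D^\natural$.

\smallskip$\bullet$ If $\Gamma\not\subset\widehat S$ and
$\pi(\Gamma)\subset C_i$, then:
\[
\widehat D\cdot\Gamma=(D-\tau_iS)\cdot\pi_*\Gamma
+\big(\pi^*(\tau_iS)-Z_i\big)\cdot\Gamma.
\]
The first term is zero and the second is nonnegative.

\smallskip$\bullet$ In the remaining case, $\pi(\Gamma)\not\subset S$. Now
$\widehat D$ is the sum of the nef class $\pi^*G$ and of
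$\pi^*(\tau S)-Z_1-Z_2$, which is effective and supported above $S$. So again
$\widehat D\cdot\Gamma\geqslant0$.

\smallskip
Choose $G_0\in\Lambda$ such that $\pi^*G_0-Z_1-Z_2$ is ample. For every
rational $\delta>0$, the class $\widehat D+\delta\,(\pi^*G_0-Z_1-Z_2)$ is
ample, so some multiple of it has a section not vanishing identically on
$\widehat S$. As $X$ is normal, this gives a section of a multiple of
$D+\delta G_0$ not vanishing identically on $S$. Hence
$D+\delta G_0\in\mathcal K$, and we let $\delta$ tend to $0$.
\end{proof}

\medskip\noindent\fbox{\bf THEOREM}\ \
{\em For jets of order $\kappa=6$, the algebras ${\sf UE}_6^n$ and
${\sf E}_6^n$ are not finitely generated, in any dimension $n\geqslant2$.}

\begin{proof}
In the coordinates $(d,a,b)$, we have:
\[
100\,F_0=(24500,48700,38900)=4839\,S+94\,L+18\,H'+5\,H.
\]
The classes $L$, $H'$, $H$ are nef and form a basis of $\Lambda_\Q$. Moreover
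$F_0\cdot C_1=-23$ and $F_0\cdot C_2=-\frac{77}{12}$. By
Propositions~\ref{conic} and~\ref{lift}, the class $F_s$ lies in the closure of
$\mathcal K$ for every small rational $s$.

Suppose that ${\sf UE}_6^2$ is finitely generated. By Proposition~\ref{cox} and
the Fact of \S2, the cone $\mathcal K$ is closed, and it is defined by finitely
many linear inequalities $\ell_j\geqslant0$. Use the coordinates $(k,k',l)$. If
$\ell_j(F_0)=0$, then dividing $\ell_j(F_s)\geqslant0$ by $s>0$ and letting $s$
tend to $0$ gives $\ell_j(0,0,1)\geqslant0$. The other $\ell_j$ are positive
near $F_0$. So $D:=(5,0,\delta)$ belongs to $\mathcal K$ for some $\delta>0$.
But:
\[
5\,\langle D,F_s\rangle=35s^2-\delta s<0\qquad\text{for }0<s<\delta/35,
\]
which contradicts \eqref{upper}. The reductions of \S2 complete the proof.
\end{proof}

\section*{\S8. Jet levels $\kappa\geqslant7$}

For the higher orders, the cone in the Fact of \S2 will fail to be closed.

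\subsection*{Binary quartics with a triple root}
The invariants of the quartic $\sum\binom4iy_iT^i$ are:
\[
I:=y_0y_4-4y_1y_3+3y_2^2,\qquad J:=\det(y_{i+j})_{0\leqslant i,j\leqslant2},
\]
of types $(2,4)$ and $(3,6)$. Their common zeros are the quartics with a root
of multiplicity at least 3, and these form an irreducible curve in $X_0$.

A nonconstant arithmetic progression $(y_0,\dots,y_4)$ gives a quartic with a
root of multiplicity exactly 3. At such a point, $dI$ and $dJ$ are independent.
Indeed, by ${\sf SL}_2$-invariance it suffices to look at $(0,1,0,0,0)$, where
they equal $-4\,dy_3$ and $-dy_4$.

Fix such a progression with $y_0y_1y_2\neq0$. Its image $o$ is a smooth point
of $X_0$. Fix $\gamma\in\C$ and put $J':=J-\gamma\,y_2I$. Complete
$I/y_2^2$ and $J'/y_2^3$ to a system of local coordinates at $o$. Let $v_o$ be
the monomial valuation which gives them the values $2$ and $3$, and the value
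$1$ to the remaining coordinate.

\begin{lemma}\label{quartic}
Let $o'\neq o$ be a point of $X_0$. There are triples $(d,a,b)$, with
directions arbitrarily close to that of $(1,2,1)$, for which some polynomial
${\sf P}$ of type $(d,a)$ satisfies $v_o({\sf P})\geqslant b$ and
${\sf P}(o')\neq0$.
\end{lemma}

\begin{proof}
On the weighted blow-up defined by $v_o$, consider the class $D=(1,2,1)$. By
\eqref{cube}, $D^3=\frac4{24}-\frac16=0$. The polynomials $I$ and $J'$ are
sections of $2D$ and $3D$. Their common zeros form one irreducible curve, on
which $D$ has degree zero since $D^3=0$. So $D$ is nef, and it is a limit of
ample rational classes. Large multiples of these have no base point.
\end{proof}

We shall apply this lemma to expansions of the form:
\begin{equation}\label{expansion}
y_i=y_i^0+\rho\,y_i^1+\rho^2\zeta\,y_i^2+{\rm O}(\rho^3).
\end{equation}
Here $y^0$ is the progression defining $o$, the vector $y^1$ is an arithmetic
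progression depending on parameters, $\zeta$ is a parameter, and $y^2$ is a
fixed vector with $dI_{y^0}(y^2)\neq0$. Both $I$ and $J$ vanish on
$y^0+\rho\,y^1$. So modulo $\rho^3$, they are constant multiples of
$\rho^2\zeta$, the constant being nonzero for $I$. We choose $\gamma$ so that
$J'={\rm O}(\rho^3)$. Then every bihomogeneous polynomial satisfies:
\begin{equation}\label{order}
{\sf P}(y)={\rm O}\big(\rho^{\,v_o({\sf P})}\big).
\end{equation}
We shall also use the following element of the Lie algebra of
${\sf G}_\kappa$:
\[
\partial:=\frac{t^2}{1+t}\,\frac d{dt},\qquad
\partial(2t+t^2)=2t^2,\qquad\partial\big(\tfrac32t^2+t^3\big)=3t^3.
\]

\subsection*{Jets of order $\kappa=7$ in dimension $n=6$}
Consider the linear form $\omega:=\det(f_1,\dots,f_6,\,\cdot\,)$ on $W$, with
coordinates $\omega_j:=\omega(t^{7-j})$. The map
$(f_1,\dots,f_6)\mapsto(f_1,\omega)$ is ${\sf G}_7$-equivariant, and it is
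dominant onto the quadric:
\[
\mathcal Q:=\big\{(f_1,\omega)\in W\times W^*:\ \omega(f_1)=0\big\}.
\]
The polynomials on $W^6$ fixed by the triangular substitutions are generated by
the coordinates of the multivectors $f_1\wedge\cdots\wedge f_j$. Hence
$\C[\mathcal Q]^{{\sf G}_7}$ is the sum of the components of ${\sf UE}_7^6$
which have equal degrees in $f_2,\dots,f_6$. This sum is the ring of invariants
of a torus, so it is finitely generated if ${\sf UE}_7^6$ is. We grade
$\C[\mathcal Q]^{{\sf G}_7}$ by the degree in $f_1$, the degree in $\omega$ and
the weight, where $\omega_j$ has weight $j-7$.

Set $Y_i:=\omega(f_1^{7-i})/\gamma_i$, with
$(\gamma_0,\dots,\gamma_4)=(\frac18,1,\frac52,2,\frac14)$. These are invariants
of weight $0$. On the slice $f_1=\varepsilon t+t^2$:
\[
\omega(f_1^{7-i})=\varepsilon^{7-2i}\sum_j\binom{7-i}{i-j}\,\omega_j\,\varepsilon^j.
\]
So $Y_i=\omega_0\,\varepsilon^{7-2i}\,y_i$, where $y$ is of the form
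\eqref{expansion} with $\rho=\varepsilon$ and:
\[
y_i^0=8-2i,\qquad y_i^1=i\,\omega_1/\omega_0,\qquad
y^2=\big(0,0,\tfrac25,2,12\big),\qquad dI_{y^0}(y^2)=\tfrac{288}5.
\]
Let ${\sf P}$ be as in Lemma~\ref{quartic}. By \eqref{order},
$p_1^{2a-7d-b}\,{\sf P}(Y)$ is an invariant polynomial on $W\times W^*$. Its
tridegree is $(a-b,\,d,\,2a-7d-b)$.

Let $\mathcal Z\subset\mathcal Q$ be the linear space on which only $p_1$,
$p_2$, $\omega_0$, $\omega_1$ may be nonzero. Take for $o'$ the image under $Y$
of a general point of $\mathcal Z$. We obtain invariants which do not vanish on
$\mathcal Z$, and whose tridegrees have directions tending to that of
$(1,1,-4)$. If $\C[\mathcal Q]^{{\sf G}_7}$ were finitely generated, the Fact
of \S2 would give an invariant of tridegree $(m,m,-4m)$, with $m\geqslant1$,
not vanishing on $\mathcal Z$. For reasons of weight, its restriction to
$\mathcal Z$ would be a nonzero multiple of $p_2^m\omega_1^m$.

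Now take the point $f_1=2t+t^2$, $\omega_0=\omega_1=1$ of $\mathcal Z$. There,
$\omega(f)={\rm Res}\,f\,(1+t)\,t^{-8}dt$, so that
$\omega(\partial f)={\rm Res}\,f'\,t^{-6}dt$ is 6 times the coefficient of
$t^6$ in $f$. The infinitesimal action of $\partial$ at this point is therefore
the vector $2\frac{\partial}{\partial p_2}-6\frac{\partial}{\partial\omega_1}$,
which is tangent to $\mathcal Z$. Invariance gives $2m-6m=0$, a contradiction.

\subsection*{Jets of order $\kappa\geqslant8$ in dimension $n=2$}
Set $Y_i:=\alpha_{i+4}\big/\binom{3/2}{i+4}$. By \eqref{slice},
$Y_i=-\frac13c_1\varepsilon^{-7-2i}\,y_i$, where $y$ is of the form
\eqref{expansion} with $\rho=\varepsilon^2$ and:
\[
y_i^0=2i+5,\qquad y_i^1=-3c_3/c_1,\qquad y_i^2=\frac1{2i+3},\qquad
dI_{y^0}(y^2)=16\int_0^1t^2(1-t^2)^4\,dt.
\]
For ${\sf P}$ as in Lemma~\ref{quartic}, it follows that
$p_1^{7d+2a-2b}\,{\sf P}(Y)$ is a bi-invariant. It has degree $3d+a-2b$ in
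$f_1$, degree $d$ in $f_2$, and weight $7d+2a-2b$.

Let $\mathcal Z:=\{\deg f_1\leqslant2,\ \deg f_2\leqslant3\}$, and choose $o'$
as before. If ${\sf UE}_\kappa^2$ were finitely generated, some bi-invariant of
degrees $3m$ and $m$ and of weight $9m$, with $m\geqslant1$, would not vanish
on $\mathcal Z$. Its restriction would be a nonzero multiple of
$p_2^{3m}q_3^m$. At the point $(2t+t^2,\frac32t^2+t^3)$, the action of
$\partial$ is the vector
$2\frac{\partial}{\partial p_2}+3\frac{\partial}{\partial q_3}$. Invariance
gives $9m=0$, again a contradiction.

Together with the reductions of \S2, this proves the remaining part of the main
theorem.

\medskip\noindent\fbox{\bf THEOREM}\ \
{\em The algebras ${\sf UE}_\kappa^n$ and ${\sf E}_\kappa^n$ are not finitely
generated for $\kappa=7$ and $n\geqslant6$, nor for $\kappa\geqslant8$ and
$n\geqslant2$.}

\end{document}
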